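# Sharp space-time Strichartz estimates for the Schrödinger equation on manifolds with boundary

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be a compact Riemannian manifold of dimension $n\ge2$ with smooth boundary. Let $\Delta$ be its Dirichlet or Neumann Laplacian, with respect to any smooth density, and let $\psi\in C_c^\infty(\mathbb R)$. We seek the best exponent $\alpha$ in

$$\|e^{ith\Delta}\psi(-h^2\Delta)f\|_{L^p([0,1];L^q(M))}\le Ch^{-\alpha}\|f\|_{L^2},\qquad 0<h\le1.\tag{1}$$

Write $\nu=\frac12-\frac1q$.

**Previous results.** Without boundary, (1) holds with $\alpha=\max(\frac n2\nu,\,n\nu-\frac1p)$ for $p>2$, by Burq–Gérard–Tzvetkov [BGT]. Ivanovici proved the same for strictly concave Dirichlet boundaries [I2]. She also showed that, at a convex boundary, whispering gallery modes force $\alpha\ge(\frac n2+\frac16)\nu$, a "loss of $1/6$" [I1]. The best known upper bounds are the following.

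- For general boundaries and $\frac1p=\frac n2\nu$, Blair–Smith–Sogge [BSS1], improving on Anton [A], obtained $\alpha=(\frac n2+\frac n6)\nu$.
- For general boundaries, they obtained $\alpha=n\nu-\frac1p$ when $\frac3p+\frac2q\le1$ for $n=2$, and when $\frac1p+\frac1q\le\frac12$ for $n\ge3$ (with $p>2$, $q<\infty$) [BSS2].
- For the Friedlander model of a convex domain, with Dirichlet conditions, Ivanovici [I3] obtained a loss of $1/4$: $\alpha=n\nu-\frac1p$ when $\frac1p\le(\frac n2-\frac14)\nu$.

Whether the loss of $1/6$ is sharp is posed as an open problem in [I3, I4]. In [I4], Strichartz estimates with loss $1/6+\varepsilon$ are conjectured for the Friedlander model and the ball. We prove them for every smooth boundary, in a range containing all space-time norms $p=q$.

**Theorem.** Let $q_*=\frac{6n+10}{3n-1}$. Suppose $2\le p,q\le\infty$ and either $p\ge q_*$ or $q\le q_*$. Then (1) holds for every

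$$\alpha>\alpha(p,q):=\max\Big\{\Big(\frac n2+\frac16\Big)\nu,\ n\nu-\frac1p\Big\}.$$

The exponent is optimal. The second term is forced by concentration at an interior point. The first is forced by the gallery wave packets of [I1], which remain concentrated on sets of volume $h^{(n-1)/2+2/3}$.

For $p=q$, the scale-invariant exponent is now known from the following values of $q$ onwards.

| | $n=2$ | $n=3$ | $n\ge4$ |
|---|---|---|---|
| any boundary [BSS2] | $5$ | $4$ | $4$ |
| Friedlander model [I3] | $14/3$ | $18/5$ | $2+\frac4{n-1/2}$ |
| any boundary, up to $h^{-\varepsilon}$ (sharp) | $22/5$ | $7/2$ | $2+\frac4{n-1/3}$ |

Summing over time intervals and frequencies gives $e^{it\Delta}:H^s\to L^p([0,1];L^q)$ for $s>\alpha(p,q)$. We do not remove the $\varepsilon$ or determine the exponent for $p<q_*<q$. Nor do we prove the pointwise bounds conjectured in [I4], which depend on exponential sum estimates; our argument avoids them.

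**Method.** The starting point is the idea of Smith and Sogge [SS]: reflect across the boundary, localize in the angle from tangency, and use the gain that small angles give above the Stein–Tomas exponent. They use this gain to pay for a sum over single reflections. We use it, with decoupling, to close an induction on scales. The induction absorbs nearby times, concave parts of the boundary, and parts where the curvature degenerates. What remains is an interaction between separated times along a strictly convex part, where we exploit tangential dispersion.

## 2. A model problem

From now on $d=n-1$, $q=q_*$, $\nu=\frac3{3n+5}$ and $\beta=\alpha(q,q)$. Then

$$\beta=n\nu-\tfrac1q,\qquad 2\beta=d\nu+\tfrac43\nu,\qquad 2+\tfrac4n<q<2+\tfrac4d\le6.$$

We use coordinates $(x,y)\in\mathbb R^d\times\mathbb R$ and write $\xi=hD_x$, $\eta=hD_y$. Symbols are Weyl quantized. The function $\chi$ is a smooth radial cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$. Unmarked norms are $L^2$ norms or $L^2$ operator norms, and $L^q(J)$ means $L^q(J\times\mathbb R^n)$.

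Let $\mathcal P$ be the class of operators

$$P=hD_t+\eta^2+|\xi|^2+\kappa(t)|y|+b(t,x,|y|,\xi),$$

where $\kappa,b$ are real, $\|\kappa\|_{C^k}\le1$, $\|b\|_{C^k}\le\varepsilon_0$, and $b=0$ for $|\xi|\ge10$. They act on functions of a fixed parity in $y$. A *wave* is a function $u=\chi(hD)U$ with $PU=0$ and $\|U(t)\|\le1$. It satisfies $\|Pu(t)\|\lesssim h$.

Let $\mathcal C=\mathcal C(h)$ be the least constant such that
$$\|u\|_{L^q([-1,1])}\le\mathcal C\,(h')^{-\beta}$$
for all $P\in\mathcal P$ and all waves with semiclassical parameter $h'\in[h,1]$. Bernstein's inequality gives $\mathcal C\lesssim h^{-1/q}$. For $|J|\le2$, Duhamel's formula gives

$$\|\chi(hD)w\|_{L^q(J)}\le\mathcal Ch^{-\beta}\Big(\inf_J\|w(t)\|+h^{-1}\|Pw\|_{L^1(J;L^2)}\Big).\tag{2}$$

**Proposition 1.** For each small $\delta>0$ there are $k,\varepsilon_0$ such that $\mathcal C(h)\lesssim h^{-C\delta}$, with $C$ depending only on $n$.

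Parameters are chosen in this order: $\delta$, then $k$, then the scales $m,v,T$ below, then $\varepsilon_0$. Finally $h$ is taken small. *Negligible* means $O(h^K)$, with the derivatives and spatial decay needed, where $K$ can be made arbitrarily large by taking $k$ large.

*Proof of the Theorem from Proposition 1.* Interior charts are covered by [BGT]. After multiplying the metric by a large constant, its coefficients in unit-size boundary normal charts are as close to Euclidean in $C^k$ as we wish. After changing $h$ by a constant factor, we may assume that $\psi$ is supported in $[-\frac14,\frac14]$.

Normalize $\|f\|=1$. Multiply the solution by a chart cutoff that is independent of $y$ near $y=0$, and extend it oddly or evenly. The result $U$ satisfies
$$\big(hD_t+\eta^2+g^{ij}(x,|y|)\xi_i\xi_j\big)U=O(h)\quad\text{in }L^\infty L^2.$$
By elliptic regularity and commutation, the same holds for $w=(1-\chi(hD))U$. Pairing with $w$ gives
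$$\tfrac12\|hDw\|^2\le(\|hD_tw\|+Ch)\|w\|.$$
Now $\|w\|\le\|hDw\|$, and Bernstein's inequality in time gives $\sup_t\|hD_tw\|\le\frac14\sup_t\|w\|$. Hence $\|hDw\|\lesssim h$, and $\|w\|_{L^q}\lesssim h^{1-n\nu}\le1$.

To bound $\chi(hD)U$, apply (2) to $\chi(hD/2)U$, with $\kappa=0$ and $b=(g^{ij}-\delta^{ij})\xi_i\xi_j\chi(\xi/5)$, cut off outside the chart. This proves the case $p=q=q_*$.

Interpolation with $L^\infty L^2$ gives the line $\frac1p=(\frac n2-\frac16)(\frac12-\frac1q)$ for $p\ge q_*$. The remaining cases follow from Hölder's inequality in time and Bernstein's inequality on $M$, a consequence of Gaussian heat kernel bounds. ∎

**Tools.** Besides stationary phase, van der Corput's lemma and Hörmander's $L^2$ theorem for oscillatory integrals, we use two results.

**(S)** [BGT, KT, KTZ] Let $P_\pm$ be $P$ with $|y|$ replaced by $\pm y$. For $a\in C_c^\infty$ and $r\ge2+\frac4n$, on bounded time intervals,
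$$\|a(hD)w\|_{L^r}\lesssim h^{-\frac n2+\frac{n+1}r}\big(\inf_t\|w(t)\|+h^{-1}\|P_\pm w\|_{L^1L^2}\big).$$

**(D)** [BD] Suppose $G(t,x)$ has spectrum in $\{|\xi|\le2,\ |hD_t+|\xi|^2|\lesssim v^2\}$. Split it into pieces $G_i$ with $\xi$ in cubes of side comparable to $v$. Then
$$\|G\|_{L^r}\lesssim_\epsilon v^{-\epsilon}\Big(\sum_i\|G_i\|_{L^r}^2\Big)^{1/2},\qquad 2\le r\le2+\tfrac4d.$$

We also record two computations. If $V(y)$ is Lipschitz with values in operators on $L^2_x$, and $a$ is Schwartz, then Schur's test gives $\|[V,a(\eta/v)]\|\lesssim (h/v)\operatorname{Lip}V$. Put
$$Q=Q_{v,T}=\chi(10\eta/v)\,\chi(y/(vT)).$$
Apply this bound to $a$ and $\eta a$. When $|\kappa|+\varepsilon_0\lesssim v/T$ and $h\le v^2T$, we obtain

$$[P,Q]=\frac hTR,\qquad \|S\langle\eta/v\rangle\|+\|S\langle y/(vT)\rangle\|\lesssim1\quad(S=Q,R).\tag{3}$$

Second, for real $F(y)$ put $A=\frac12(F\eta+\eta F)$ and $V=\kappa|y|+b$. Then

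$$\frac d{dt}\langle Aw,w\rangle=2\!\int\! F'|\eta w|^2-\frac{h^2}2\!\int\! F'''|w|^2-\langle FV_yw,w\rangle+\frac2h\operatorname{Re}\langle Aw,iPw\rangle.\tag{4}$$

## 3. Away from glancing

**Lemma 2.** For every wave $u$ and $0<v,T\le1$,
$$\|(1-Q)u\|_{L^q([-2,2])}\lesssim(vT)^{-C}h^{-\beta}.$$

*Proof.* Write
$$(1-Q)u=w+\chi(10\eta/v)\big(1-\chi(y/(vT))\big)u,\qquad w=(1-\chi(10\eta/v))u.$$
The second term is bounded by applying (S) to the parts of $(1-\chi(y/(vT)))u$ in $\pm y>0$.

For $w$, apply (4) with $F=\arctan(y/L)$ and $L=Kh/v$. The function $w$ is the convolution of $\eta w$ with a kernel of mass $O(1/v)$ that decays rapidly at scale $h/v$. Hence
$$\int F'|w|^2\lesssim v^{-2}\int F'|\eta w|^2.$$
Since $|F'''|\lesssim L^{-2}F'$, the $F'''$ term is absorbed when $K$ is a large constant. Thus $\iint F'(|w|^2+|\eta w|^2)\lesssim v^{-C}$. As $|\eta|\le2$ on the spectrum of $w$, this implies

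$$\|w|_{y=0}\|_{L^2_{t,x}}+\|\eta w|_{y=0}\|_{L^2_{t,x}}\lesssim v^{-C}.\tag{5}$$

Let $a(\eta)$ equal $1$ on the spectrum of $w$ and be supported in $v\lesssim|\eta|\lesssim1$. Then $w=w_++w_-$, where $w_\pm=a(\eta)1_{\pm y>0}w$, and
$$P_\pm w_\pm=\mp ih\,a(\eta)\big(\eta(\delta_{y=0}w)+\delta_{y=0}\eta w\big)+O_{L^2}(h/v).$$

The proof of (5) applies equally to solutions of $P_\pm U=0$ cut off to these frequencies. By duality, the boundary source above, divided by $h$ and integrated against the propagator of $P_\pm$, has $L^2$ norm $O(v^{-C})$. Since $q>2$, (S) and the Christ–Kiselev lemma [CK] bound the Duhamel integral as claimed. ∎

## 4. The small-angle gain

**Lemma 3.** There is $c=c(k,n)>0$ with the following property. Let $J$ have length $T$, and suppose
$$T,v\le c,\qquad T^{k/3}\le v,\qquad T^{1+j}|\kappa^{(j)}|\le cv\ \text{ on }2J\quad(0\le j\le k).$$
If $\varepsilon_0,h$ are small in terms of lower bounds for $v,T$, then every wave satisfies
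$$\|u\|_{L^q(\frac12J)}\le h^{-\beta}\big(Cv^{\nu/4}N_J\,\mathcal C+C_{v,T}\big),$$
where $C$ is independent of $v,T$, and
$$N_J^2=T^2+\frac1T\int_J\|\langle\eta/v\rangle^{-1}u\|^2\,dt\lesssim1.$$

The hypotheses always hold when $v$ is small and $T=cv$.

*Proof.* Let $\psi_J(t)$ be a bump on $J$ equal to $1$ on $\frac12J$. By Lemma 2 it suffices to estimate $w=\psi_JQu$. By (3),
$$\|w\|_X:=T^{-1/2}\|w\|_{L^2L^2}+T^{1/2}h^{-1}\|Pw\|_{L^2L^2}\lesssim N_J.$$
Changing $\kappa$ outside $J$, we may assume $|\kappa|\lesssim v/T$ everywhere. Constants in the $O(h^j)$ terms below may depend on $v,T$.

*Step 1: localization near the tangential paraboloid.* Let $\Pi=1-\chi\big((hD_t+|\xi|^2)/(Kv^2)\big)$. It commutes with $Q$, and
$$(hD_t+|\xi|^2)\Pi w=-(\eta^2+\kappa|y|+b)\Pi w+O(h)\quad\text{in }L^2L^2.$$
Because of the cutoffs in $Q$, and since $\varepsilon_0\le v^2$, the right side has norm at most $Cv^2\|\Pi w\|+O(h)$. The left side has norm at least $Kv^2\|\Pi w\|$. For a large constant $K$, we conclude that $\Pi w$ and $hD_t\Pi w$ are $O(h)$ in $L^2L^2$. By Sobolev embedding, $\|\Pi w\|_{L^q}=O(h^{1-(n+1)\nu})=O(1)$.

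*Step 2: decoupling.* Apply (D) to $(1-\Pi)w$ for each $y$, with $\epsilon=\nu/12$ and cubes of diameter $v/10$. Then use Minkowski's inequality in $y$.

Split each frequency piece of $w$, centred at $\xi_i$, by a smooth partition of unity into $x$-cubes of diameter $vT$ moving with velocity $2\xi_i$. Denote all the resulting pieces by $w_i$. The commutators of these cutoffs with $P$ are $O(h/T)$ in the square-sum sense, with a constant independent of $v,T$. For $hD_t+|\xi|^2$ this is because $|\xi-\xi_i|\le v$; for $b$ it is because $\varepsilon_0$ is small. Thus

$$\|w\|_{L^q}\lesssim v^{-\nu/12}\Big(\sum_i\|w_i\|_{L^q}^2\Big)^{1/2}+C_{v,T},\qquad\sum_i\|w_i\|_X^2\lesssim N_J^2.\tag{6}$$

*Step 3: rescaling.* Let $(t_0,x_i,0,\xi_i)$ be the centre of $w_i$, and let $b_0$ be the Taylor polynomial of $b$ of degree $k-1$ there. Let $z_0(t)$ be the Hamiltonian trajectory of $r_0=|\xi|^2+b_0|_{y=0}$ through $(x_i,\xi_i)$. It lies within $O(\varepsilon_0)$ of the free trajectory.

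Conjugate by the phase-space translation along $z_0(t)$ and by a scalar phase. With $z=(x,\xi)$ and $r=|\xi|^2+\kappa|y|+b$, this replaces $r$ by
$$r(t,z_0+z,y)-r_0(t,z_0)-\nabla r_0(t,z_0)\cdot z.$$
Rescale $t-t_0$ by $T$ and $(x,y)$ by $vT$, and divide the operator by $v^2$. The new parameter is $h'=h/(v^2T)$, and the operator becomes
$$h'D_t+\eta^2+|\xi|^2+\tfrac12b_{\xi\xi}\,\xi\cdot\xi+\frac Tv\big(\kappa+\partial_yb_0(t,z_0,0)\big)|y|+\tilde b.$$
Here $b_{\xi\xi}$ is evaluated at the centre. By Taylor's formula, on bounded sets,
$$\|\tilde b\|_{C^k}\lesssim\varepsilon_0\big(T+v+v^{-2}(T+v)^k\big)\lesssim c\,\varepsilon_0.$$

A linear change of $x$ close to the identity removes the $b_{\xi\xi}$ term. Cut off $\tilde b$ outside a fixed neighbourhood of the region where the rescaled $w_i$ is localized, and cut off the coefficient of $|y|$ in time. For small $c$, the resulting operator is in $\mathcal P$. These cutoffs change the equation by $O(h^2)$, square-summably in $i$, which is harmless because $h\,\mathcal C\lesssim1$. Also $\chi(h'D)$ fixes the rescaled $w_i$ up to a negligible error.

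Apply (2) and undo the scaling. The factor that arises is
$$T^{1/q}(vT)^{-n\nu}(v^2T)^\beta=v^{\nu/3}.$$
So $\|w_i\|_{L^q}\lesssim v^{\nu/3}\mathcal Ch^{-\beta}\|w_i\|_X$, up to the harmless errors. Now use (6). ∎

## 5. The induction

Fix a small $m>0$ and an interval $I$ of length $m/4$.

**Lemma 4 (concave intervals).** Suppose $\kappa\le-m/2$ on $2I$, and let $0<\lambda<1$. If $\varepsilon_0,h$ are small in terms of $v,m,\lambda$, then every wave satisfies
$$\int_{2I}\|\langle\eta/v\rangle^{-\lambda/2}u\|^2\,dt\le C_{m,\lambda}v^\lambda.$$

*Proof.* Apply (4) to $w=Bu$, with $B=\langle\eta/v\rangle^{-\lambda/2}$ and $F=\tanh(y/(Kh^{2/3}))$. Write $o(1)$ for quantities tending to zero with $h,\varepsilon_0$, for fixed $v,K$.

Up to $o(1)$, both $F$ and $|F|$ commute with $\eta$ and $B$, and $|F|^{1/2}$ commutes with $\eta B'/B$. Since $\|\eta B^2u\|\lesssim v^\lambda$, both $\langle Aw,w\rangle$ and the contribution of $BPu$ to (4) are $O(v^\lambda)+o(1)$. The terms containing $b$ are $o(1)$.

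Next, $F(y)(|y|-|y'|)-|F(y)|(y-y')$ vanishes unless $yy'<0$, and is $O(h^{-2/3}|y-y'|^2)$. Hence $F[|y|,B]=ih|F|B'+o(h)$. As $|\eta B'/B|\le\lambda/2$, the contribution of $\kappa[|y|,B]u$ to (4) is at least $-\lambda|\kappa|\int|F||w|^2-o(1)$. Therefore
$$\frac d{dt}\langle Aw,w\rangle\ge2\!\int\! F'|\eta w|^2+(1-\lambda)|\kappa|\!\int\!|F||w|^2-CK^{-3}\|w\|^2-Cv^\lambda-o(1).$$

Poincaré's inequality on $|y|\le2h^{2/3}$ gives
$$\|w\|^2\lesssim K\int\big(F'|\eta w|^2+|F||w|^2\big).$$
Choose $K$ large in terms of $m,\lambda$ and integrate in time. ∎

**Lemma 5 (convex intervals).** Suppose $\kappa\ge m/2$ on $2I$. If $v$ is small, and then $\varepsilon_0,h$ are small, every wave satisfies
$$\|u\|_{L^q(I)}\le h^{-\beta}\big(Cv^{\nu/4}\mathcal C+C_{m,v}h^{-C\delta}\big).$$

This is proved in Sections 6–8.

*Proof of Proposition 1.* We cover the times at which $\kappa$ is small as in the proof of Sard's theorem. Fix an integer $l$ with $l\nu/4>1/q$, and take $k\ge3l$. Split $[-1,1]$ into intervals of small length $T_0$, and put $m=T_0^l$. On each interval, $\kappa$ is within $m$ of a Taylor polynomial $\pi$ of degree less than $l$. The set $\{|\pi|\le2m\}$ in that interval has at most $l$ components.

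Place a component of length $T_1$ in the middle half of an interval $J$ of length $T=2\max(T_1,m)$. Then $T^{1+j}|\kappa^{(j)}|\lesssim m$ on $2J$ for $j\le k$. This is trivial if $T_1\le m$. Otherwise it follows from Taylor's formula and the equivalence of norms on polynomials of degree less than $l$.

Lemma 3 therefore applies with $v$ a large constant times $m$. These $O(1/T_0)$ intervals contribute at most
$$h^{-\beta}\big(CT_0^{-1/q}m^{\nu/4}\mathcal C+C_m\big)$$
to $\|u\|_{L^q}$. Fix $T_0$ so that the coefficient of $\mathcal C$ is at most $\frac14$.

At the remaining times $|\kappa|\ge m$. Cover them by $O(1/m)$ intervals $I$ as in Lemma 4 or Lemma 5. Cover each concave $I$ by the middle halves of boundedly overlapping intervals $J$ of length $cv$. By Lemma 4,
$$\sum_JN_J^q\lesssim\sum_JN_J^2\le C_{m,\lambda}v^{\lambda-1}.$$
Choose $\lambda$ with $(1-\lambda)/q\le\nu/8$. Lemma 3 then gives
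$$\|u\|_{L^q(I)}\le h^{-\beta}\big(C_mv^{\nu/8}\mathcal C+C_{m,v}\big).$$

Use Lemma 5 on the convex intervals, and fix $v$ small in terms of $m$. The resulting bound holds for all small parameters $h'\ge h$, and parameters bounded below are trivial. Thus $\mathcal C\le\frac12\mathcal C+C'h^{-C\delta}$. Since $\mathcal C$ is finite, the proposition follows. ∎

## 6. Convex intervals

We begin the proof of Lemma 5. Implicit constants may now depend on $m$. Modify $P$ outside $2I$ so that $\kappa\approx1$ at all times, and so that $\kappa=1$ and $b=0$ near $t_*=-3$. Let $\mathcal U(t)$ be the propagator from time $t_*$. We must estimate $\chi(hD)\mathcal U(t)f$ on $I$, where $\|f\|\le1$. We use (2) and Lemma 3 only on $2I$.

### Removing high normal energies

Let $\Omega=\eta^2+|y|$ and $f_0=\chi(\xi/20)\chi(h^{-2\delta}\Omega)f$. The multiplier $\chi(\xi/20)$ commutes with $P$ up to $O(h^2)$. So $(1-\chi(\xi/20))f$ contributes $O(h)$ in $L^\infty L^2$, which is harmless by Bernstein's inequality.

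The energy $\langle(\eta^2+\kappa|y|+b-b|_{y=0})U,U\rangle$ of a solution is comparable to $\langle\Omega U,U\rangle$. Its time derivative is $O(\langle|y|U,U\rangle)$. Take $Q=Q_{v_1,v_1}$ with $v_1=h^{4\delta}$. Gronwall's inequality and (3) give $\|\Omega^{1/2}\mathcal U(t)^*S^*\|\lesssim v_1$ for $S=Q,R$. Hence
$$\|S\,\mathcal U(t)(1-\chi(h^{-2\delta}\Omega))\|\lesssim h^{3\delta}.$$

Let $U$ be the solution with these high-energy data. Applying (2) on $O(1/v_1)$ intervals of length $v_1$ gives $\|\chi(hD)QU\|_{L^q(I)}\lesssim h^\delta\mathcal Ch^{-\beta}$. Lemma 2 gives $\|\chi(hD)(1-Q)U\|_{L^q(I)}\lesssim h^{-\beta-C\delta}$, since the commutator $[Q,\chi(hD)]=O(h^{1-8\delta})$ is harmless. It remains to treat $f_0$.

### The parametrix

We use the Airy ansatz of Ludwig, Melrose, Taylor and Eskin; compare [ILLP]. A finite Taylor expansion suffices. We work on $y\ge0$ and extend by parity.

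The normalized eigenfunctions of $\Omega$ are $c_j\operatorname{Ai}(h^{-2/3}(y-\omega_j))$. Here $\omega_j=h^{2/3}a_j$, and the $-a_j$ are the zeros of $\operatorname{Ai}$ or of $\operatorname{Ai}'$, according to the parity. If $\omega_j\approx\theta^2$, then
$$h^{-2/3}c_j^2\approx(h\theta)^{-1},\qquad\omega_{j+1}-\omega_j\approx h/\theta.$$
The spacing implies

$$\int_{|\tau-\tau_0|\le s}\Big|\sum_{\omega_j\approx\theta^2}z_je^{-i\tau\omega_j/h}\Big|^2d\tau\lesssim(s+\theta)\sum_j|z_j|^2.\tag{7}$$

Put $X=(t,x)$ and $r=|\xi|^2+\kappa y+b$. We seek a phase
$$\Theta=\varphi+\tfrac13\sigma^3-\sigma(\omega-ye),\qquad\varphi=\sum_{i\ge0}\omega^i\varphi_i+y^2g.$$
The $\varphi_i$ are functions of $(X,\zeta)$, with $\zeta$ in a fixed ball. Also $e=\sum e_i$ and $g=\sum g_i$, where $e_i,g_i$ are homogeneous polynomials of degree $i$ in $(y,\omega)$ with coefficients depending on $(X,\zeta)$. All sums are finite. We require, for a large $K$,

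$$\Theta_t+\Theta_y^2+r(t,x,y,\Theta_x)=(\text{smooth})\cdot\Theta_\sigma+O(|(y,\omega,\sigma)|^K).\tag{8}$$

Give $\sigma$ weight $1$ and $y,\omega$ weight $2$. Expand the left side and reduce it modulo $\Theta_\sigma=\sigma^2-\omega+ye$. We cancel the terms in order of weight.

- *Weight 0.* Solve $\partial_t\varphi_0+r(t,x,0,\partial_x\varphi_0)=0$ with $\varphi_0(t_*)=x\cdot\zeta$. Then $\varphi_0=x\cdot\zeta-(t-t_*)|\zeta|^2+O(\varepsilon_0)$, with derivatives. Let $\mathcal X=\partial_t+r_\xi\cdot\partial_x$ be the associated transport field.
- *Weight 2.* Take $e_0=r_y(t,x,0,\partial_x\varphi_0)^{1/3}\approx1$ and $\mathcal X\varphi_1=-e_0^2$.
- *Weight $2i+1$, $i\ge1$.* The new term is $2\sigma e_0\partial_y(y^2g_{i-1})$. The known terms are divisible by $y$, because the left side of (8) is even in $\sigma$ at $y=0$. So $g_{i-1}$ can be chosen to cancel them.
- *Weight $2i$, $i\ge2$.* With $Z=ye_{i-1}$, the new terms are $\omega^i\mathcal X\varphi_i+2e_0(\omega-ye_0)Z_y-e_0^2Z$. The operator acting on $Z$ is diagonal in the basis $\omega^{i-j}(\omega-ye_0)^j$, with nonzero eigenvalues $-(2j+1)e_0^2$. So we can solve for $Z$, and one choice of $\mathcal X\varphi_i$ makes $Z|_{y=0}=0$.

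Take $\varphi_i(t_*)=0$ for $i\ge1$. Near $t_*$ this gives $e=1$ and $\varphi=x\cdot\zeta-(t-t_*)(|\zeta|^2+\omega)$.

Let $f_j(\zeta)$ be the coefficients of $f$ in the Airy basis and the semiclassical Fourier transform in $x$. Define
$$Ef=\frac{\chi(h^{-\delta}y)}{(2\pi h)^{d/2}}\sum_j\chi(h^{-2\delta}\omega_j)\,c_j\int e^{i\varphi/h}a(X,\zeta)\operatorname{Ai}\!\big(h^{-2/3}(ye-\omega_j)\big)\chi(\zeta/20)f_j\,d\zeta,$$
with $\omega=\omega_j$ in $\varphi$ and $e$. The boundary condition holds exactly, because $\varphi_y=0$ at $y=0$ and $a$ is independent of $y$. Moreover,
$$e^{i\varphi/h}\operatorname{Ai}\!\big(h^{-2/3}(ye-\omega)\big)=(2\pi h^{1/3})^{-1}\int e^{i\Theta/h}d\sigma.$$

Split the sum dyadically into ranges $\omega_j\approx\theta^2$, where $h^{1/3}\lesssim\theta\lesssim h^\delta$. Put $s_\theta=h^{-\delta/4}\theta$. For $y\ge0$, integration by parts in $\sigma$ shows that the region $\sigma^2+y\gtrsim s_\theta^2$ is negligible.

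Apply $P$, use (8), and integrate by parts in $\sigma$. Up to negligible terms, this replaces $a$ by the uniformly smooth amplitude

$$h\big(-i\mathcal Xa+c(X,\zeta)a+O(|y|+|\omega|+|\sigma|+h)\big)\tag{9}$$

for some smooth $c(X,\zeta)$. Choose $a$ so that the first two terms cancel and $a(t_*)=1$. Then $Ef(t_*)=f_0$ up to a negligible error.

**Lemma 6.** Let $\max(\theta^2,h^{1/3})\lesssim s\le h^{\delta/2}$. For $y\in\mathbb R$ put
$$Wf=h^{-n/2}\theta^{-1/2}\sum_{\omega_j\approx\theta^2}\iint e^{i\Theta/h}A(X,y,\zeta,\omega_j,\sigma)f_j(\zeta)\,d\sigma\,d\zeta,$$
where $A$ is supported in $|\zeta|\lesssim1$, $|y|+|\omega|+|\sigma|\lesssim s$, and $|\partial^\gamma A|\lesssim s^{-|\gamma|}$. On bounded time intervals,
$$\|Wf\|_{L^\infty L^2}\lesssim(1+s/\theta)^{1/2}\|f\|,\qquad\|Wf\|_{L^2L^2}\lesssim(s/\theta)^{1/2}\|f\|.$$
If $s\lesssim\theta$ and $q_0=2+\frac4n$, then also $\|Wf\|_{L^{q_0}}\lesssim(h\theta)^{-1/q_0}\|f\|$.

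*Proof.* Put $G(\zeta,\tau)=\sum_jf_j(\zeta)e^{-i\tau\omega_j/h}$. Fourier inversion gives $Wf(t)=\theta^{-1/2}\mathcal F_tG$, where
$$\mathcal F_tG=(2\pi)^{-1}h^{-(n+2)/2}\int e^{i(\Theta+\tau\omega)/h}AG\,d\sigma\,d\omega\,d\zeta\,d\tau.$$
Consider the mixed Hessian of this phase in $(x,y,\sigma,\omega)$ and $(\zeta,\tau,\sigma,\omega)$. Its determinant is $\pm e_0\det\partial_x\partial_\zeta\varphi_0+O(s)$, which is bounded away from zero. So $\mathcal F_t$ is a Fourier integral operator of order zero associated with a canonical graph. Since $s\gtrsim h^{1/3}$, it is bounded on $L^2$.

Decompose $f=\sum f^i$ by a pseudodifferential partition of tangential phase space into cubes of side $s$, so that $\sum\|f^i\|^2\lesssim\|f\|^2$. Let $(x_i(t),\xi_i(t))$ be the trajectory of $r|_{y=0}$ starting at the centre $(x_i,\zeta_i)$ of the $i$th cube. Integration by parts in $x$ and $\zeta$ shows that $Wf^i(t)$ is microlocalized within $O(s)$ of this trajectory. Hence these functions are almost orthogonal.

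Integration by parts in $\omega$ restricts $\tau$ to $|\tau-\tau_i(t)|\lesssim s$, where $\tau_i(t)=-\varphi_1(t,x_i(t),\zeta_i)$. Up to negligible terms,
$$\|Wf(t)\|^2\lesssim\theta^{-1}\sum_i\int_{|\tau-\tau_i(t)|\lesssim s}\|G^i(\cdot,\tau)\|^2d\tau.$$
The first bound follows from (7). For the second, integrate in $t$ using $\tau_i'=e_0^2\approx1$, and apply (7) on an interval of length $O(1)$.

Finally, (8) gives $P_+W=(h/s)W'$ up to a negligible error, with $W'$ of the same form. Apply (S) on intervals $J$ of length $s$. This gives $\|Wf\|_{L^{q_0}(J)}\lesssim h^{-1/q_0}m_J$, where
$$m_J=s^{-1/2}\big(\|Wf\|_{L^2(J)}+\|W'f\|_{L^2(J)}\big).$$
By the first two bounds, $m_J\lesssim\|f\|$ and $\sum m_J^2\lesssim\theta^{-1}\|f\|^2$. Sum the $q_0$th powers. ∎

By (9) and Lemma 6 with $s=s_\theta$,
$$\|PEf\|_{L^2L^2}\lesssim\sum_\theta hs_\theta(s_\theta/\theta)^{1/2}\lesssim h^{1+\delta/2}.$$
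So the energy estimate and (2) give

$$\|\chi(hD)(\mathcal Uf_0-Ef)\|_{L^q(I)}\lesssim h^{\delta/2}\mathcal Ch^{-\beta}.\tag{10}$$

### Near and far times

Let $\mathcal T=1_I\chi(hD)E$ and $T=cv$. Split the kernel of $\mathcal T\mathcal T^*$ using the cutoff $\chi((t-t')/T)$. This cutoff is an integral of characters in $t-t'$ against a function of bounded $L^1$ norm, so inserting it costs only a constant in operator norm.

The near part couples each time interval of length $T$ to $O(1)$ others. Its $L^{q'}\to L^q$ norm is therefore at most $C\sup_{|J|=T}\|1_J\mathcal T\|_{L^2\to L^q}^2$. By Lemma 3 and (10), this is at most
$$h^{-2\beta}\big(Cv^{\nu/4}\mathcal C+C_v\big)^2.$$

For the far part, let $K_\theta$ be the kernel of $EE^*$ on $y,y'\ge0$, with a smooth dyadic cutoff to $\omega_j\approx\theta^2$, multiplied by $1-\chi((t-t')/T)$. Lemma 5 follows once we prove

$$\|K_\theta\|_{L^{q'}\to L^q}\lessapprox h^{-2\beta}.\tag{11}$$

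Here $\lessapprox$ allows a factor $h^{-C\delta}$. From now on, constants may also depend on $v$.

The phase of $K_\theta$ has $\zeta$-Hessian $-2(t-t')\mathrm{Id}+o(1)$ as $\varepsilon_0,h\to0$, and $|t-t'|\ge T$. Stationary phase in $\zeta$ gives, up to a negligible error,

$$K_\theta=h^{-\frac d2-\frac23}\sum_jc_j^2\iint e^{\frac ih\left(S+\frac13(\sigma^3+\sigma'^3)-(\sigma+\sigma')\omega_j\right)}A\,d\sigma\,d\sigma'.\tag{12}$$

Here $S$ is the critical value of
$$\varphi(X,y,\zeta,\omega)-\varphi(X',y',\zeta,\omega)+\sigma y\,e(X,y,\zeta,\omega)+\sigma'y'e(X',y',\zeta,\omega).$$
It is a uniformly smooth function of $X,X',y,y',\omega$ and of the products $\sigma y$, $\sigma'y'$. The amplitude $A$ is a uniformly smooth function times cutoffs to $\omega\approx\theta^2$ and $|\sigma|,|\sigma'|\lesssim s_\theta$.

## 7. Proof of (11) for $\theta\le h^{1/6}$

Write $s=s_\theta$. Then $s^6\lessapprox h$, and we may assume $y,y'\lesssim s^2$.

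**Step 1: tangential dispersion.** We claim that, for fixed $X,X'$,

$$\|K_\theta(X,X')\|_{L^2_{y'}\to L^2_y}\lessapprox h^{-d/2}.\tag{13}$$

The variables $y,y'$ perturb the $\zeta$-phase by $O(s^3)$. Taylor expansion of the critical value therefore gives
$$S=S_0(\omega)+S_1(y,\sigma,\omega)+S_2(y',\sigma',\omega)+\mathcal R,$$
where
$$S_1=\sigma y(\gamma_0+\gamma_1\omega+\gamma_2y)+\gamma_3y^2,\qquad\gamma_0\approx1,$$
and $S_2$ has the same form. The remainder $\mathcal R$ and its derivatives in the scaled variables $(y,y',\omega)/s^2$, $(\sigma,\sigma')/s$ are $O(s^6)$.

Substitute $\tilde\sigma=\sigma(1-\gamma_1y)$. Then $S_1+\frac13\sigma^3-\sigma\omega=\Gamma(y,\tilde\sigma)-\tilde\sigma\omega$, where $\Gamma_{y\tilde\sigma}\approx1$. Do the same for $\sigma'$.

Expand the amplitude, including $e^{i\mathcal R/h}$, in a Fourier series in the five scaled variables. The coefficients have $\ell^1$ norm $\lessapprox1$. Each term gives an operator $h^{-d/2}Z_1D_0Z_2^*$, with $D_0$ bounded and diagonal on $\ell^2$. Up to cutoffs and unimodular factors in $y$ and $\tilde\sigma$ separately,
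$$Z_1z=(h\theta)^{-1/2}\int e^{i\Gamma(y,\tilde\sigma)/h}\sum_jz_je^{-i\tilde\sigma\omega_j/h}\,d\tilde\sigma,$$
and $Z_2$ is similar. Hörmander's theorem in the scaled variables and (7) give
$$\|Z_i\|\lesssim(h\theta)^{-1/2}h^{1/2}s^{1/2}\lessapprox1.$$
This proves (13).

Put $\rho=h^{1/3-\delta}$, so that $s^2\le\rho$. For an interval $J$ of length $\rho$, let $Y_J=L^q(J\times\mathbb R^d;L^2_y)$. Interpolate (13) with the fixed-time $L^2$ bound from Lemma 6, and use Hölder's inequality in time:

$$\|K_\theta\|_{Y_{J'}^*\to Y_J}\lessapprox\rho^{2/q}h^{-d\nu}.\tag{14}$$

By (8), applying $P/h$ to $K_\theta$ on either side, or on both, gives kernels of the same form. They also satisfy (14).

**Step 2: normal Strichartz estimates.** Choose smooth partitions $\sum_D\psi_D(t,x)^2=1$ and $\sum_i\Pi_i(\xi)^2=1$ into cubes of side $\rho$. Let $D$ have time projection $J$, and let $U$ be supported in $|y|\lesssim\rho$. We claim

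$$\|\psi_D\Pi_iU\|_{L^q}\lessapprox h^{-2\nu/3}\big(\|U\|_{Y_J}+\rho^{-2}\|PU\|_{Y_J}\big).\tag{15}$$

Replace $r$ by its first-order Taylor polynomial in $(t,x,|y|,\xi)$ at the centre of the cubes, with $y=0$. On $\psi_D\Pi_iU$ this costs $O(\rho^2)\|U\|_{Y_J}$. The commutator $[P,\psi_D\Pi_i]$ costs $O(h/\rho)=O(\rho^2)$. These bounds hold on $Y_J$ because the tangential kernels are dominated, uniformly in $y$, by integrable convolution kernels.

Along a family of parallel lines in $(t,x)$, the resulting operator is $hD_t+\eta^2+\bar\kappa|y|+V(t)$, with $V$ real and $\bar\kappa=O(1)$. Remove $V$ by a phase, and rescale $t$ by $h^{1/3}$ and $y$ by $h^{2/3}$. We obtain $h^{2/3}(D_t+D_y^2+\bar\kappa|y|)$.

The operator in parentheses satisfies the unit-time $L^6_{t,y}$ Strichartz estimate. Indeed, this holds with $\langle y\rangle$ in place of $|y|$ by Fujiwara's dispersive estimate [F], and the difference of the potentials is bounded. Since $q\le6$, Duhamel's formula, rescaling and integration over the lines give (15).

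Apply (15) to $K_\theta$, take adjoints, and apply it again. With (14) and $h\le\rho^2$, this gives

$$\|\psi_D\Pi_iK_\theta\Pi_{i'}\psi_{D'}\|_{L^{q'}\to L^q}\lessapprox\rho^{2/q}h^{-d\nu-4\nu/3}=\rho^{2/q}h^{-2\beta}.\tag{16}$$

**Step 3: summation.** Let $S_*(X,X')$ be the value of $S$ at $y=y'=\omega=0$. The $(x,x')$-gradient of the phase in (12) is $\nabla S_*+O(s^2)$. So the operator in (16) is negligible unless the frequency cubes $i,i'$ lie within $O(\rho)$ of $\partial_xS_*$ and $-\partial_{x'}S_*$, evaluated on $D\times D'$. Call such quadruples $(D,i,D',i')$ *related*.

Fix the time projections $J,J'$. Since $\partial_x\partial_{x'}S_*=-\frac1{2(t-t')}\mathrm{Id}+o(1)$, each of the pairs $(D,D')$, $(D,i)$ and $(D',i')$ determines a related quadruple up to $O(1)$ choices. Write $G_{D,i}=\psi_D\Pi_iG$. We claim that, for $1\le r\le2$,

$$\sum_{\text{related}}\|G_{D,i}\|_{L^r}\|H_{D',i'}\|_{L^r}\lesssim\|G\|_{L^r(J)}\|H\|_{L^r(J')}.\tag{17}$$

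For $r=2$, use Cauchy–Schwarz and orthogonality. For $r=1$, sum over $(D,D')$ and use $\sum_D\sup_i\|G_{D,i}\|_{L^1}\lesssim\|G\|_{L^1(J)}$, which holds because the kernels of the $\Pi_i$ have a common integrable majorant. Bilinear interpolation of the map $(G,H)\mapsto(G_{D,i}\otimes H_{D',i'})\in\ell^1(L^r)$ gives (17).

By (16), (17) with $r=q'$, and Hölder's inequality over the $O(1/\rho)$ time intervals,
$$|\langle K_\theta H,G\rangle|\lessapprox\rho^{2/q}h^{-2\beta}\sum_{J,J'}\|G\|_{L^{q'}(J)}\|H\|_{L^{q'}(J')}\lesssim h^{-2\beta}\|G\|_{L^{q'}}\|H\|_{L^{q'}}.$$
This proves (11) for $\theta\le h^{1/6}$.

## 8. Proof of (11) for $h^{1/6}\le\theta\lesssim h^\delta$

Put $\Lambda=\theta^3/h$, so that $\Lambda\theta^3\ge1$ and $\Lambda\ge h^{-1/2}$. Up to negligible errors we may now restrict to $|\sigma|,|\sigma'|\lesssim\theta$ and $y,y'\lesssim\theta^2$.

Let $B$ be a large constant. Let $K^0$ be the part of (12) cut out by $\chi(\sigma/(B\theta^2))\chi(\sigma'/(B\theta^2))$, and let $K^1=K_\theta-K^0$. We claim

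$$|K^0|\lesssim h^{-d/2-3/4}\theta^{1/2},\qquad|K^1|\lessapprox h^{-d/2-2/3}.\tag{18}$$

The kernel $K^0$ contains the swallowtail caustics responsible for the loss of $1/4$ in [I3, ILLP].

**Deduction of (11).** Both $K_\theta$ and $K^0$ are time cutoffs of products $W_1W_2^*$ as in Lemma 6, with $s\approx\theta$ and $s\approx\theta^2$ respectively. So $K^1$ is bounded on $L^2$, and interpolation with (18) gives
$$\|K^1\|_{L^{q'}\to L^q}\lessapprox h^{-(d/2+2/3)2\nu}=h^{-2\beta}.$$

For $K^0$, Lemma 6 gives
$$\|K^0\|_{L^{q_0'}\to L^{q_0}}\lesssim(h\theta)^{-n/(n+2)},\qquad\|K^0\|_{L^2\to L^2}\lesssim\theta.$$
Interpolate (18) and these two bounds with weights $\frac43\nu$, $\frac{n+2}3\nu$ and $\frac{2n-1}3\nu$. The weights sum to $1$ and produce the exponent $q$. We obtain
$$\|K^0\|_{L^{q'}\to L^q}\lesssim h^{-2\beta}\theta^{(n+1)\nu/3}\le h^{-2\beta}.$$

**Proof of (18).** We use the Airy–Poisson formula, as in [ILLP, I3]. Twice the phase function of $\operatorname{Ai}$, or of $\operatorname{Ai}'$, gives a smooth increasing function $\mathcal L$ with the following properties [DLMF, §9.8]:

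- $\mathcal L(a)-\frac43a^{3/2}$ is a symbol of order zero;
- the $a_j$ are the points where $\mathcal L\in2\pi\mathbb Z$;
- $c_j^2=2\pi h^{-2/3}/\mathcal L'(a_j)$.

Poisson summation then gives
$$\sum_jc_j^2G(\omega_j)=h^{-4/3}\sum_{N\in\mathbb Z}\int e^{iN\mathcal L(h^{-2/3}\omega)}G(\omega)\,d\omega.$$

Put $\omega=\theta^2w$ and replace $(\sigma,\sigma')$ by $(\theta\sigma,\theta\sigma')$. Then
$$K_\theta=h^{-d/2}\theta^{-2}\Lambda^2\sum_NI_N,\qquad I_N=\iiint e^{i\Lambda\Psi_N}A\,dw\,d\sigma\,d\sigma',$$
where $A$ is uniformly smooth and
$$\Psi_N=\Sigma+\tfrac13(\sigma^3+\sigma'^3)-(\sigma+\sigma')w+N\big(\tfrac43w^{3/2}+O(\Lambda^{-1})\big),\qquad\Sigma=\theta^{-3}S.$$
Since $S$ depends on the original $\sigma,\sigma'$ only through $\sigma y$ and $\sigma'y'$,
$$|\partial_w^i\partial_{\sigma,\sigma'}^j\Sigma|\lesssim\theta^{2i+3j-3}\qquad(i+j\ge1).$$

At $y=y'=\omega=0$, the critical point equation says that $X$ and $X'$ lie on one integral curve of $\mathcal X$. There $S_\omega=\varphi_1(X)-\varphi_1(X')=-\int_{t'}^te_0^2$. Hence $|\partial_w\Sigma|\approx\theta^{-1}$, and only $|N|\approx\theta^{-1}$ contribute. For these, $|\partial_w^2\Psi_N|\approx\theta^{-1}$.

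Let $w_N$ be the critical point in $w$ at $\sigma=\sigma'=0$. If there is none near the support of $A$, then $I_N$ is negligible. Put $\mu=1/\partial_w^2\Psi_N(w_N)$, so that $|\mu|\approx\theta$. For general $\sigma,\sigma'$ the critical point is $w_N+\mu(\sigma+\sigma')+O(\theta^2)$, with derivatives. Stationary phase in $w$ gives
$$I_N=(\theta/\Lambda)^{1/2}\iint e^{i\Lambda\Phi_N}A_N\,d\sigma\,d\sigma',$$
$$\Phi_N=\text{const}+\lambda_N\sigma+\lambda_N'\sigma'+\tfrac13(\sigma^3+\sigma'^3)-\tfrac\mu2(\sigma+\sigma')^2+\mathcal R_N.$$
Here $A_N$ is uniformly smooth, and $\mathcal R_N$ vanishes to second order at $0$ and is $O(\theta^2)$ with its derivatives. Also $\lambda_N=\partial_\sigma\Sigma(w_N,0,0)-w_N$, so $|\lambda_N-\lambda_{N'}|\approx\theta|N-N'|$. The same holds for $\lambda_N'$.

Partition each of the variables $\sigma,\sigma'$ into the *inner* piece $\chi(\cdot/(B\theta))$, assigned size $B\theta$, and *outer* dyadic pieces. Let the sizes be $r,r'$. By symmetry we may assume that $r\le r'$, and that $\sigma'$ is outer unless both pieces are inner.

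If $|\lambda_N|\gg r^2+\theta$, each integration by parts in $\sigma$ gains $(\Lambda\theta r)^{-1}\le\theta\lesssim h^\delta$. So only $O(1+r^2/\theta)$ values of $N$ contribute.

*Suppose $\sigma'$ is outer.* Rescale $\sigma'$ by $r'$ and apply stationary phase, with large parameter $\Lambda r'^3$. This gives a factor $(\Lambda r')^{-1/2}$ and an amplitude of bounded variation in $\sigma$. If there is no nearby critical point, integration by parts bounds the double integral by $rr'(\Lambda r'^3)^{-1}$, which is at least as good as the bounds below.

The critical point has $\sigma$-derivative $O(\theta/r')=O(1/B)$. So the remaining phase $\tilde\Phi(\sigma)$ satisfies
$$\tilde\Phi''=2\sigma+O(\theta),\qquad\tilde\Phi'''=2+O(B^{-3})+O(\theta^2).$$

If $\sigma$ is outer, the second derivative test bounds the contribution to $\sum|I_N|$ by
$$(1+r^2/\theta)(\theta/\Lambda)^{1/2}(\Lambda r')^{-1/2}(\Lambda r)^{-1/2}\lesssim\Lambda^{-3/2}\theta^{-1/2}\le\Lambda^{-4/3}.$$
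If $\sigma$ is inner, the third derivative test gives
$$(\theta/\Lambda)^{1/2}(\Lambda r')^{-1/2}\Lambda^{-1/3}\lesssim\Lambda^{-4/3}.$$
There are $O(\log^2(1/h))$ pairs of pieces, and $\theta^{-2}\Lambda^{2/3}=h^{-2/3}$. This proves (18) for $K^1$.

*Suppose both pieces are inner.* Put $(\sigma,\sigma')=\mu(u,u')$. On a bounded set, $\mu^{-3}\Phi_N$ equals
$$\tfrac13(u^3+u'^3)-\tfrac12(u+u')^2$$
plus an affine function, plus an error that is $O(\theta)$ with its derivatives.

The Hessian of this cubic always has rank at least one. Where it is degenerate, its kernel is spanned by $(1,2u-1)$, and the third derivative in that direction is $2+2(2u-1)^3$. Among degenerate points, this vanishes only at the origin. There, eliminating $u+u'$ leaves $(u-u')^4/32$ plus higher-order terms.

Near every point we may therefore use stationary phase in one variable and van der Corput's lemma of order at most four in the other. These conditions are stable under small perturbations, and large linear terms make the phase nonstationary. By compactness, the double integral is $O(\theta^2(\Lambda\theta^3)^{-3/4})$. Only $O(1)$ values of $N$ contribute, so
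$$|K^0|\lesssim h^{-d/2}\theta^{-2}\Lambda^2(\theta/\Lambda)^{1/2}\theta^2(\Lambda\theta^3)^{-3/4}=h^{-d/2-3/4}\theta^{1/2}.$$

This proves (18), and with it (11), Lemma 5, Proposition 1 and the Theorem. ∎
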